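\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[teo]{Definition}
\theoremstyle{remark}
\newtheorem{oss}[teo]{Remark}

\newcommand{\re}{\mathbb{R}}
\newcommand{\dK}{\,d\mathcal K}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title[1-D symmetry for all powers below one half]
{One-dimensional symmetry for nonlinear fractional diffusion equations for all powers below one half}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider bounded solutions of $(-\Delta)^su=f(u)$ with $0<s<1/2$. For every such $s$ and every nonlinearity $f$, we prove that global minimizers and monotone solutions in $\re^3$, and layer solutions in $\re^4$, depend on one variable only. This completes, to all $0<s<1$, a three-dimensional theorem of Cabr\'e and Cinti.

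For the fractional Allen-Cahn equation and every $0<s<1/2$, we obtain the same conclusion for stable solutions in $\re^3$ and for monotone solutions in $\re^4$. We also prove that stable nonlocal minimal cones in $\re^3$ are flat for every value of the fractional parameter. The last three statements were known only near the two ends of the range.
\end{abstract}

\maketitle

\section{Introduction and results}

This paper concerns the one-dimensional (1-D) symmetry of bounded solutions of
\begin{equation}\label{eq}
(-\Delta)^su=f(u)\quad\text{in }\re^n .
\end{equation}
Throughout, $f$ is of class $C^{1,\gamma}$ with $\gamma>\max\{0,1-2s\}$. A function is called 1-D if it has the form $g(e\cdot x)$, and monotone if $\partial_eu>0$ in $\re^n$ for some direction $e$.

For the equation $-\Delta u=u-u^3$, De Giorgi conjectured that bounded monotone solutions are 1-D when $n\le8$. The cases $n=2,3$ were settled in \cite{GG,AC}. The case $n=4$ has been obtained recently in \cite{CFFFS,LLW}, and a proof up to $n=8$ is presented in the preprint \cite{OAI}.

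For \eqref{eq}, bounded stable solutions in $\re^2$ are 1-D for all $s$ and $f$; see \cite{CSM,CSi2,SiV}. Cabr\'e and Cinti \cite{CC1,CC} proved that bounded global minimizers and bounded monotone solutions in $\re^3$ are 1-D for all $f$, provided $1/2\le s<1$. They left open the range $s<1/2$, where the energy grows too fast for their Liouville argument. For $s\geq1/2$, Savin \cite{Sa1,Sa2} later treated minimizers of double-well energies up to dimension $7$. For $s=1/2$, Figalli and Serra \cite{FS} classified stable solutions in $\re^3$ and monotone solutions in $\re^4$.

When $s<1/2$, the results that we know in dimensions $n\ge3$ all concern double-well potentials. Dipierro, Serra, and Valdinoci \cite{DSV} proved an improvement of flatness theorem. It gives the symmetry of monotone solutions in $\re^3$, with limits $\pm1$ in \cite{DSV} and without them in \cite{DFV}. Cabr\'e, Cinti, and Serra \cite{CCS2} reduced the classification of stable solutions to that of stable nonlocal minimal cones. These cones are known to be flat in two regimes. For $s$ close to $1/2$, this was shown in \cite{CCS1} for $n=3$, in \cite{CDSV} for $n=4$, and in \cite{DSTV} for $n\le7$. For $s$ close to $0$ and $n=3$, it was shown by Tsiamis \cite{T}. (Our $2s$ is called $s$ in most of these papers.) For intermediate $s$, even minimizers in $\re^3$ had not been classified. Here we treat the whole interval $0<s<1/2$, and we allow arbitrary nonlinearities.

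We recall the setting of \cite{CC}. The $s$-extension $v$ of $u$ (see \cite{CS}) is the bounded function in $\re^{n+1}_+=\{(x,\lambda):\lambda>0\}$ with trace $u$ which solves
\begin{equation}\label{ext}
\operatorname{div}(\lambda^{1-2s}\nabla v)=0\ \text{ in }\re^{n+1}_+,\qquad
-d_s\lambda^{1-2s}\partial_\lambda v=f(v)\ \text{ on }\{\lambda=0\},
\end{equation}
where $d_s>0$ is a constant. Let $G'=-f$ and let $c_u$ be the minimum of $G$ on $[\inf u,\sup u]$. We write $K=|x-\bar x|^{-n-2s}$, and $c_{n,s}K$ is the kernel of $(-\Delta)^s$. A bar over a function means that it is evaluated at the second variable of integration.

\begin{defin}
Let $u$ be a bounded solution of \eqref{eq}.
\begin{enumerate}
\item[a)] $u$ is a \emph{global minimizer} if, in every cylinder $C_R=B_R\times(0,R)$, its extension minimizes $\frac{d_s}2\int_{C_R}\lambda^{1-2s}|\nabla v|^2+\int_{B_R}G(v(x,0))$ among functions with the same values on $\partial C_R\cap\{\lambda>0\}$.
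\item[b)] $u$ is \emph{stable} if $\frac{c_{n,s}}2\iint(\xi-\bar\xi)^2K\,dx\,d\bar x\ge\int f'(u)\xi^2dx$ for all Lipschitz $\xi$ with compact support. Equivalently, $d_s\int\lambda^{1-2s}|\nabla\Xi|^2\ge\int f'(u)\Xi(x,0)^2dx$ for all compactly supported $\Xi$ of finite energy.
\item[c)] $u$ is a \emph{layer solution} if $\partial_{x_n}u>0$ and $u(x',x_n)\to\pm1$ as $x_n\to\pm\infty$ for every $x'$.
\end{enumerate}
\end{defin}

Global minimizers and monotone solutions are stable (see \cite{CSi2,CC}). Our first result removes the restriction on $s$ from \cite[Theorem 1.5]{CC}.

\begin{teo}\label{T1}
Let $n=3$, $0<s<1$, and let $f$ be any $C^{1,\gamma}$ nonlinearity with $\gamma>\max\{0,1-2s\}$. Let $u$ be a bounded global minimizer or a bounded monotone solution of \eqref{eq}.

Then, $u$ is 1-D.
\end{teo}

The new case $s<1/2$ is a consequence of the next theorem, which also covers stable solutions and dimension four.

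\begin{teo}\label{T2}
Let $0<s<1/2$, let $f$ be any $C^{1,\gamma}$ nonlinearity with $\gamma>1-2s$, and let $u$ be a bounded solution of \eqref{eq}. Suppose that $n=3$ and $u$ is stable, or that $n=4$ and $u$ is monotone. Assume also that either
\begin{equation}\label{pot}
\int_{B_R}\{G(u)-c_u\}\,dx\le CR^{n-2s}\quad\text{for some $C$ and all }R>2,
\end{equation}
or $n<10s$.

Then, $u$ is 1-D.
\end{teo}

\begin{cor}\label{C}
Let $0<s<1/2$.
\begin{enumerate}
\item[i)] If $f(u)=u-u^3$ and $|u|<1$, every stable solution of \eqref{eq} in $\re^3$ and every monotone solution in $\re^4$ is 1-D.
\item[ii)] For any $f$ as in Theorem \ref{T2}, every layer solution in $\re^4$ is 1-D.
\end{enumerate}
\end{cor}

The proof also classifies the stable cones of $\re^3$ for the nonlocal perimeter of \cite{CRS}. Given a measure $\mu$, we set
$$d\mathcal K=K\,d\mu(x)\,d\mu(\bar x).$$
Let $E$ be a cone whose boundary is smooth and has zero nonlocal mean curvature away from $0$. Let $\nu$ be its inner unit normal and $\mu$ the area measure of $\partial E$. As in \cite{DdPW,CCS1,T}, $E$ is called stable if
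\begin{equation}\label{stcone}
\iint|\nu-\bar\nu|^2\xi^2\dK\le\iint(\xi-\bar\xi)^2\dK\quad\text{for all }\xi\in C_c^\infty(\partial E\setminus\{0\}).
\end{equation}

\begin{teo}\label{T3}
Let $0<s<1/2$, and let $E\subset\re^3$ be a stable nonlocal minimal cone whose boundary is nonempty and smooth away from $0$.

Then, $E$ is a half-space.
\end{teo}

\begin{oss}
By \cite{CRS,SV,BFV}, minimizing cones in $\re^3$ are smooth away from the vertex. Hence they are flat. It follows that, for all $0<s<1/2$, minimizers of the nonlocal perimeter in $\re^3$ have smooth boundary and, by \cite{FV}, entire nonlocal minimal graphs in $\re^4$ are hyperplanes.

We do not know whether \eqref{pot} can be dropped from Theorem \ref{T2} when $n\ge10s$. Our method gives nothing new for $s\ge1/2$, nor for stable solutions in dimensions $n\geq4$.
\end{oss}

We now describe the proof. We work with the measure $\mu=|\nabla u|\,dx$ and the direction $\nu=\nabla u/|\nabla u|$. The basic test function is $(|\nabla u|-b\cdot\nabla u)\eta$, where $b$ is a constant vector. It produces an inequality in which $f$ does not appear. For $b=0$ this is the nonlocal version of the Sternberg-Zumbrun inequality \cite{SZ}; compare \cite{FS}.

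The inequality passes to blow-down limits, which are homogeneous. Since $f$ is arbitrary, these limits could take many values, so we must handle general $BV$ functions on the sphere $S^2$. We choose for $\eta$ the optimal profile of the fractional Hardy inequality, as is done for cones in \cite{DdPW,CCS1,T}. This leads to the following two kernels, which are the $B_s$ and $W_s$ of \cite{T}. For $\kappa=1/2-s$ and $t\in[-1,1)$, set $N_\tau(t)=(2\cosh\tau-2t)^{\kappa-2}$ and
$$
k(t)=\int_\re\cosh(\kappa\tau)\,N_\tau(t)\,d\tau,\qquad
h(t)=\int_\re\{\cosh(\kappa\tau)-1\}\,N_\tau(t)\,d\tau .
$$
The main new ingredient is the next result. For small $s$, the flatness of stable cones with almost constant normal is proved in \cite{T}. Here no closeness to a plane is assumed.

\begin{teo}\label{sphere}
Let $0<s<1/2$ and $w\in BV(S^2)$. Write $Dw=\nu\,m$ with $|\nu|=1$, and assume that $m(S^2)=1$. Set $b=\int\nu\,dm$ and $\zeta=1-b\cdot\nu$. Suppose that
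\begin{equation}\label{sph}
\iint(1-\nu\cdot\bar\nu)\,k(p\cdot q)\,dm(p)dm(q)\le\iint\zeta\bar\zeta\,h(p\cdot q)\,dm(p)dm(q)<\infty .
\end{equation}

Then, $\nu$ is constant $m$-almost everywhere.
\end{teo}

It remains to go back from the blow-downs to $u$. The theorem of \cite{DSV} uses the structure of the potential. We replace it by the following statement, valid for all $f$.

\begin{teo}\label{flat}
Let $n\ge3$, $0<s<1/2$, and let $u$ be a bounded stable solution of \eqref{eq}. Suppose that every sequence $R_j\to\infty$ has a subsequence along which $u(R_j\,\cdot)$ converges in $L^1_{\rm loc}$ to a step function, that is, to $\alpha+\beta\operatorname{sign}(e\cdot x)$ for some $\alpha\in\re$, $\beta>0$, and $|e|=1$.

Then, $u$ is 1-D.
\end{teo}

Its proof follows the classical scheme of excess decay by linearization. That scheme is used in \cite{W} for the Allen-Cahn equation and in \cite{WW} for nonlocal minimal surfaces. We linearize the equation for $\nu$ itself, so that no graphical approximation is needed.

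The plan of the paper is the following.
\begin{itemize}
\item In section 2 we derive the stability inequality and a $BV$ estimate.
\item In section 3 we study blow-down limits.
\item In section 4 we prove Theorem \ref{sphere}.
\item In section 5 we classify homogeneous limits and prove Theorem \ref{T3}.
\item In section 6 we prove Theorem \ref{flat}.
\item In section 7 we deduce Theorems \ref{T1} and \ref{T2} and Corollary \ref{C}.
\end{itemize}
In sections 2 to 6 we always assume $0<s<1/2$ and $n\ge3$.

\section{Stability inequality and $BV$ estimate}

Let $u$ be a bounded stable solution. By \cite[Lemma 4.4]{CSi1}, $V=\nabla u$ is bounded and Lipschitz. Let $Lg(x)=\int(g-\bar g)K\,d\bar x$. Since $2s<1$, this integral converges absolutely when $g$ is bounded and Lipschitz. Differentiating \eqref{eq} gives $LV=c_{n,s}^{-1}f'(u)V$. We set $\mu=|V|\,dx$ and, where $V\ne0$, $\nu=V/|V|$.

\begin{lem}\label{L-stab}
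Let $\psi,\eta\in C_c^\infty(\re^n)$, $b\in\re^n$, and $\zeta=1-b\cdot\nu$. Then,
\begin{equation}\label{jac}
\iint(\nu-\bar\nu)(\psi-\bar\psi)\dK=\iint|\nu-\bar\nu|^2\,\nu\,\psi\dK
\end{equation}
and
\begin{equation}\label{key}
\iint|\nu-\bar\nu|^2\eta^2\dK+\iint(\zeta-\bar\zeta)(\eta^2-\bar\eta^2)\dK\le\iint\zeta\bar\zeta\,(\eta-\bar\eta)^2\dK .
\end{equation}
\end{lem}

\begin{proof}
All integrals converge absolutely, because $|\nu-\bar\nu||\bar V|\le2|V-\bar V|$. Set $\varrho(x)=\frac12\int|\nu-\bar\nu|^2K\,d\mu(\bar x)$. At points where $V\ne0$ we have $|V|-|\bar V|=\nu\cdot(V-\bar V)-(1-\nu\cdot\bar\nu)|\bar V|$. Therefore
$$
L|V|=c_{n,s}^{-1}f'(u)|V|-\varrho,\qquad
\int(\nu-\bar\nu)K\,d\mu(\bar x)=LV-\nu L|V|=\varrho\,\nu .
$$
Integrating the second identity against $\psi\,d\mu$ and symmetrizing, we get \eqref{jac}.

The function $F=|V|-b\cdot V=\zeta|V|$ is bounded and Lipschitz. It vanishes on $\{V=0\}$, and elsewhere it satisfies $LF=c_{n,s}^{-1}f'(u)F-\varrho$. Moreover,
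$$
\frac12\iint(\eta F-\bar\eta\bar F)^2K\,dx\,d\bar x=\int\eta^2F\,LF\,dx+\frac12\iint F\bar F(\eta-\bar\eta)^2K\,dx\,d\bar x .
$$
Hence stability with $\xi=\eta F$ gives
\begin{equation}\label{pre}
\iint|\nu-\bar\nu|^2\zeta\,\eta^2\dK\le\iint\zeta\bar\zeta\,(\eta-\bar\eta)^2\dK .
\end{equation}
Take the scalar product of \eqref{jac}, for $\psi=\eta^2$, with $b$. Combining the result with \eqref{pre} and using $\zeta+b\cdot\nu=1$, we obtain \eqref{key}.
\end{proof}

The next estimate is due to \cite{CCS2,GL}, after \cite{CSV}. We include a proof because our $f$ is less regular than in \cite{CCS2}.

\begin{lem}\label{L-BV}
For some constant $C$ depending only on $n$, $s$, and $\|u\|_{L^\infty}$,
\begin{equation}\label{BV}
\mu(B_r(x))\le Cr^{n-1}\quad\text{for all }x\in\re^n,\ r>0 .
\end{equation}
\end{lem}

\begin{proof}
Each function $u(x_0+r\,\cdot)$ is a stable solution for the nonlinearity $r^{2s}f$. So it suffices to bound $\Theta=\sup_x\mu(B_1(x))$, which is finite. Take $\eta\in C_c^\infty(B_2)$ with $\eta\ge0$ and $\eta=1$ in $B_1$. For $b=0$, \eqref{key} can be rearranged as
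$$
2\iint(1-\nu\cdot\bar\nu)\,\eta\bar\eta\dK\le\iint V\cdot\bar V\,(\eta-\bar\eta)^2K\,dx\,d\bar x .
$$
The left-hand side is at least $c\{\mu(B_1)^2-|\int_{B_1}V|^2\}$, and $|\int_{B_1}V|\le C$ by the divergence theorem. On the right we integrate by parts in $\bar x$. Since $2s<1$,
$$\int|\nabla_{\bar x}\{(\eta-\bar\eta)^2K\}|\,d\bar x\le C(1+|x|)^{-n-2s}.$$
Thus the right-hand side is at most $C\int(1+|x|)^{-n-2s}d\mu\le C\Theta$. The same holds for any center, so $\Theta^2\le C+C\Theta$.
\end{proof}

Summing \eqref{BV} over dyadic annuli we find, for all $x$, $\delta>0$, and $\eta\in C_c^\infty$,
\begin{gather}
\int_{B_\delta(x)}|x-\bar x|^2K\,d\mu(\bar x)\le C\delta^{1-2s},\qquad
\int_{\re^n\setminus B_\delta(x)}K\,d\mu(\bar x)\le C\delta^{-1-2s},\label{nearfar}\\
\int(\eta-\bar\eta)^2K\,d\mu(\bar x)\le C_\eta(1+|x|)^{-n-2s}.\label{cut}
\end{gather}
Then \eqref{key} with $b=0$ yields
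\begin{equation}\label{en}
\iint|\nu-\bar\nu|^2\eta^2\dK\le C_\eta .
\end{equation}
These bounds hold, with the same constants, for all rescalings of $u$.

\section{Blow-down limits}

Let $u$ be a bounded stable solution and $R_j\to\infty$. Let $u_j=u(R_j\,\cdot)$, with associated $\mu_j$, $\nu_j$, and $s$-extension $v_j$. By \eqref{BV}, a subsequence of $u_j$ converges in $L^1_{\rm loc}$ to a bounded function $w\in BV_{\rm loc}(\re^n)$. We call $w$ a \emph{blow-down} of $u$, and we denote its $s$-extension by $W$. Half-balls of $\re^{n+1}_+$ centered at $0$ are denoted by $B_R^+$, and
$$D(R)=R^{2s-n}\int_{B_R^+}\lambda^{1-2s}|\nabla v|^2dx\,d\lambda .$$

\begin{lem}\label{L-comp}
Write $Dw=\nu\mu$ with $|\nu|=1$. Along a subsequence, the following hold.
\begin{enumerate}
\item[i)] $\int\varphi(x,\nu_j)\,d\mu_j\to\int\varphi(x,\nu)\,d\mu$ for all $\varphi\in C_c(\re^n\times S^{n-1})$.
\item[ii)] The pair $(\mu,\nu)$ satisfies \eqref{key}, \eqref{BV}, and \eqref{en}. If $\partial_{x_n}u>0$, then $\nu_n\ge0$ and
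\begin{equation}\label{mon}
\iint|\nu-\bar\nu|^2\nu_n\psi\dK\le\iint(\nu_n-\bar\nu_n)(\psi-\bar\psi)\dK\quad\text{for }0\le\psi\in C_c^\infty .
\end{equation}
\item[iii)] $D$ is bounded, and $D(R_j)\to\int_{B_1^+}\lambda^{1-2s}|\nabla W|^2$.
\end{enumerate}
\end{lem}

\begin{proof}
i) Along a subsequence, the images of $\mu_j$ under $x\mapsto(x,\nu_j(x))$ converge weakly to a measure on $\re^n\times S^{n-1}$. Disintegrate it as $\mu_*\otimes\pi_x$, and let $\vartheta(x)$ be the barycenter of the probability measure $\pi_x$. Then $Dw=\vartheta\mu_*$.

Let $\eta\geq0$. By \eqref{en}, the integrals $\iint(1-\nu_j\cdot\bar\nu_j)\eta\bar\eta K\,d\mu_jd\mu_j$ are bounded. We truncate $K$ from above, let $j\to\infty$, and remove the truncation. Since $1-\vartheta\cdot\bar\vartheta\ge(1-|\vartheta|)(1-|\bar\vartheta|)$, the measure $\sigma=(1-|\vartheta|)\eta\mu_*$ satisfies $\iint K\,d\sigma d\sigma<\infty$.

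Now divide a cube $Q$ into $l^n$ equal cubes $Q_i$. Then
$$\iint K\,d\sigma d\sigma\ge c\,l^{n+2s}\sum_i\sigma(Q_i)^2\ge c\,l^{2s}\sigma(Q)^2 ,$$
with $c$ independent of $l$. Hence $\sigma=0$, that is, $|\vartheta|=1$. This means that $\pi_x$ is the Dirac mass at $\vartheta(x)$, and i) follows.

ii) By i), the product measures also converge. This gives \eqref{BV} and, by lower semicontinuity, \eqref{en}. The first integrals in \eqref{key} and \eqref{mon} have nonnegative integrands, so they are lower semicontinuous too. Consider the other integrals. By \eqref{nearfar}, \eqref{en}, and Cauchy-Schwarz, the region $\{|x-\bar x|<\delta\}$ contributes $O(\delta^{1/2-s})$ and the region $\{|x-\bar x|>1/\delta\}$ contributes $O(\delta^{1+2s})$, uniformly in $j$. Thus these integrals converge. We conclude by passing to the limit in \eqref{key} and in the last component of \eqref{jac}.

iii) We have $v_j(\cdot,\lambda)=P_\lambda*u_j$, where $P_\lambda(y)=c\lambda^{2s}(\lambda^2+|y|^2)^{-(n+2s)/2}$. The gradient of $P_\lambda$ in $(y,\lambda)$ has zero integral in $y$ and is bounded by $CP_\lambda/\lambda$. By \eqref{BV},
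$$\|u_j(\cdot-y)-u_j\|^2_{L^2(B_1)}\le C\min\{1,|y|\}.$$
Fix $\theta$ with $s<\theta<\min\{2s,1/2\}$. Minkowski's inequality gives $\|\nabla v_j(\cdot,\lambda)\|_{L^2(B_1)}\le C\lambda^{\theta-1}$, and this bound holds for every rescaling of $u$. The function $\lambda^{1-2s}\lambda^{2\theta-2}$ is integrable on $(0,1)$, and $\nabla v_j\to\nabla W$ locally uniformly in $\{\lambda>0\}$. The claim follows by dominated convergence in $\lambda$.
\end{proof}

The next lemma is the only place where the alternative in Theorem \ref{T2} is used.

\begin{lem}\label{L-hom}
Assume that $u$ is not constant, and that either \eqref{pot} holds or $n<10s$.

Then, every blow-down of $u$ is homogeneous of degree zero and is not constant.
\end{lem}

\begin{proof}
Let $X=(x,\lambda)$, $r=|X|$, and $I(R)=\int_{B_R^+}\lambda^{1-2s}r^{2s-n}v_r^2$. We claim that
\begin{equation}\label{claim}
I(\infty)<\infty\qquad\text{and}\qquad\liminf_{R\to\infty}D(R)>0 .
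\end{equation}
The integral defining $I$ is scale invariant, so the first property gives $X\cdot\nabla W=0$. By Lemma \ref{L-comp} iii), the second shows that $W$ is not constant. It remains to prove \eqref{claim}.

\textbf{Case 1}: \eqref{pot} holds. Let $\Pi(R)=\int_{B_R}\{G(u)-c_u\}$ and $\phi=\frac{d_s}2D+R^{2s-n}\Pi$. The monotonicity formula of Cabr\'e and Cinti \cite[proof of Proposition 3.2]{CC} states that
$$\phi'(R)=d_sI'(R)+2sR^{2s-n-1}\Pi(R).$$
Both terms on the right are nonnegative and $\phi$ is bounded, so both are integrable. Thus $I(\infty)<\infty$ and, since $\Pi$ is nondecreasing, $\Pi(R)=o(R^{n-2s})$. Hence $\frac{d_s}2D(R)\to\phi(\infty)>0$.

\textbf{Case 2}: $n<10s$. We use a computation of Cabr\'e and Sanz-Perela \cite{CSP}, which extends one in \cite{CFRS}. Let $Z=X\cdot\nabla v$ and $d=n-2s$. By \cite[Proposition 4.6]{CSi1}, $|\nabla_xv|+\lambda^{1-2s}|v_\lambda|\le C$. Moreover, $Z$ has locally finite energy: each $v_{x_i}$ extends a bounded Lipschitz function, and $\lambda v_{\lambda\lambda}=(2s-1)v_\lambda-\lambda\Delta_xv$.

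By scaling, $Z$ solves the first equation in \eqref{ext}, with boundary condition $-d_s\lambda^{1-2s}Z_\lambda=f'(u)Z+2sf(u)$. Test this problem and \eqref{ext} with $Z\eta^2$, and use stability with $\Xi=Z\eta$. We get
\begin{align*}
0&\le\int\lambda^{1-2s}\left\{Z^2|\nabla\eta|^2+2s\nabla v\cdot\nabla(Z\eta^2)\right\}\\
&=\int\lambda^{1-2s}\left\{Z^2|\nabla\eta|^2+2sZ\,\nabla v\cdot\nabla\eta^2-s|\nabla v|^2\left(d\,\eta^2+X\cdot\nabla\eta^2\right)\right\}.
\end{align*}
For the equality we used $\nabla v\cdot\nabla Z=|\nabla v|^2+\frac12X\cdot\nabla|\nabla v|^2$ and integrated by parts. There is no boundary term, since $\lambda^{2-2s}|\nabla v|^2\to0$ as $\lambda\to0$.

Take $\eta=\max\{r,\eps\}^{-d/2}$ in $B_R^+$, cut off in $B_{2R}^+\setminus B_R^+$. The last expression in braces is nonpositive for $r<\eps$. For $\eps<r<R$ it equals $-\frac d4(10s-n)r^{-d}v_r^2$. Letting $\eps\to0$, we obtain $I(R)\le CD(2R)$. Now $D$ is bounded, and $I(\infty)>0$ because $u$ is continuous and not constant. This proves \eqref{claim}.
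\end{proof}

\section{An inequality on the sphere}

In this section we prove Theorem \ref{sphere}. Recall that $\kappa=1/2-s\in(0,1/2)$. Set
$$
Y(t)=\frac{1+t}{1-t},\qquad h_0=\frac{h(-1)}{k(-1)},\qquad
A=\frac1{\pi k(-1)}\int_0^\pi\{h(\cos\theta)-h(-1)\}\,d\theta .
$$
The function $h$ is positive, increasing, and convex, because each $N_\tau$ is. We first estimate the kernels.

\begin{lem}\label{L-ker}
We have $k\ge k(-1)(1+Y)$, $\ h_0+2A<1$, and $A<1/3$.
\end{lem}

\begin{proof}
Let $\ell^2=(1-t)/2$, so that $\ell^{-2}=1+Y(t)$. Let $y=\sinh(\tau/2)$. The quotient $\omega(y)=\cosh(\kappa\tau)/\cosh(\tau/2)$ is nonincreasing in $|y|$, and
$$
k(t)=c\int_\re\omega(y)(y^2+\ell^2)^{\kappa-2}dy=c\,\ell^{2\kappa-3}\int_\re\omega(\ell y)(y^2+1)^{\kappa-2}dy\ge\ell^{-2}k(-1).
$$

Next, the substitution $r=e^\tau$ gives two Beta integrals:
$$
k(-1)=\frac{\Gamma(2-2\kappa)}{\Gamma(4-2\kappa)}=\frac1{(2-2\kappa)(3-2\kappa)},\qquad
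k(-1)-h(-1)=\frac{\Gamma(2-\kappa)^2}{\Gamma(4-2\kappa)} .
$$
It also gives $h(t)=\int_0^1r^{1-2\kappa}(1-r^\kappa)^2(1-2rt+r^2)^{\kappa-2}dr$. Hence $4\int_0^\pi h(\cos\theta)\,d\theta$ is the sharp constant of the Hardy inequality for the Gagliardo seminorm of order $1-\kappa$ in $\re^2$. Its value is known (see \cite[Theorem 1.1 and the formula following it]{FrS}):
$$
4\int_0^\pi h(\cos\theta)\,d\theta=2\pi\,\frac{\Gamma(1-\kappa/2)^2}{\Gamma(\kappa/2)^2}\,\frac{|\Gamma(\kappa-1)|}{\Gamma(2-\kappa)} .
$$
Therefore,
$$
h_0+A=\frac{\kappa(3-2\kappa)}{4(1-\kappa)}\,e^{\Lambda(\kappa)-2\Lambda(\kappa/2)},\qquad\text{where }\Lambda(t)=\log\frac{\Gamma(1+t)}{\Gamma(1-t)} .
$$
The function $(\log\Gamma)''(t)=\sum_{i\ge0}(t+i)^{-2}$ is decreasing and convex. So $\Lambda$ is concave on $[0,1)$ with $\Lambda(0)=0$, and the exponential factor is at most $1$. Since $3-2\kappa\le4(1-\kappa)$, we get
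$$h_0+A\le\kappa<1/2 .$$
This proves that $h_0+2A<1$, and that $A<1/3$ when $\kappa\le1/3$.

Let now $\kappa>1/3$. By the convexity and monotonicity of $(\log\Gamma)''$,
$$
-\log(1-h_0)=\log\frac{\Gamma(2)\Gamma(2-2\kappa)}{\Gamma(2-\kappa)^2}\ge\kappa^2(\log\Gamma)''(2-\kappa)\ge\kappa^2(\log\Gamma)''(5/3)\ge\tfrac34\kappa^2 .
$$
In the last step we used $(\log\Gamma)''(t)\ge1/t+1/(2t^2)$. Thus
$$h_0\ge\tfrac34\kappa^2\left(1-\tfrac38\kappa^2\right)\ge\tfrac{87}{128}\kappa^2>\tfrac23\kappa^2,$$
and $A<\kappa-\frac23\kappa^2<1/3$.
\end{proof}

The kernel $h$ is singular, and $m$ might concentrate. The next lemma shows that concentration is paid for by oscillation of $\nu$. It uses only that $\nu m$ is a gradient. The integration by parts in its proof is of the type found in the Pleijel-Ambartzumian identities of integral geometry \cite{Am}.

\begin{lem}\label{L-cal}
Let $w$, $\nu$, and $m$ be as in Theorem \ref{sphere}. For all $p,a\in S^2$ with $a\perp p$,
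$$
\int\frac{h(p\cdot q)-h(-1)}{k(-1)}\,dm(q)\le A+A\int\left(1-a\cdot\nu(q)\right)\left(1+\tfrac23Y(p\cdot q)\right)dm(q).
$$
\end{lem}

\begin{proof}
By convexity, $h-h(-1)$ is a superposition, with respect to a nonnegative measure, of the functions $g(t)=(t-t_0)_+$ with $t_0\in[-1,1)$. So it suffices to prove the inequality with $g$ in place of $(h-h(-1))/k(-1)$, and with $A_g=\frac1\pi\int_0^\pi g(\cos\theta)\,d\theta$ in place of $A$.

\textbf{Step 1}. Define $\Psi(\theta)=\int_0^\theta\{g(\cos\theta')-A_g\}\,d\theta'$ and $\chi(\cos\theta)=\Psi(\theta)/\sin\theta$. Explicitly,
$$
\chi(\cos\theta)=
\begin{cases}
1-(t_0+A_g)\,\theta/\sin\theta&\text{if }\cos\theta\ge t_0,\\
A_g\,(\pi-\theta)/\sin\theta&\text{if }\cos\theta\le t_0 .
\end{cases}
$$
The number $t_0+A_g$ is the mean of $\max\{\cos\theta,t_0\}$, so it is nonnegative. Hence $\chi\in C^1([-1,1])$ is nondecreasing and positive. In particular,
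\begin{equation}\label{Psi}
\Psi'=\chi\cos\theta-\chi'\sin^2\theta\le\chi\cos\theta .
\end{equation}
Since $\Psi(\pi)=0$ and $g\geq0$, we also have $\Psi(\theta)\le A_g(\pi-\theta)$. Let $y=(\pi-\theta)/2$. The elementary inequality $3y\le2\sin y+\tan y$ gives
\begin{equation}\label{chi}
\frac{\chi(\cos\theta)}{A_g}\le\frac{y}{\sin y\cos y}\le\frac2{3\cos y}+\frac1{3\cos^2y}\le\frac13+\frac2{3\cos^2y}=1+\frac23Y(\cos\theta).
\end{equation}

\textbf{Step 2}. Let $\psi(q)=\chi(p\cdot q)\,(a\times p)\cdot q$. This function is $C^1$, and the tangent field $q\times\nabla\psi$ is divergence free on $S^2$. Thus
\begin{equation}\label{closed}
\int\nu\cdot(q\times\nabla\psi)\,dm=0 .
\end{equation}
The measure $m$ has no atoms, so we may assume $q\ne\pm p$. Write $q=p\cos\theta+e_1\sin\theta$ with $e_1\perp p$ a unit vector. Set $e_2=p\times e_1$ and $e_1'=-p\sin\theta+e_1\cos\theta$. Then, for some angles $\alpha$ and $\beta$,
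$$a=e_2\cos\alpha+e_1\sin\alpha,\qquad\nu(q)=e_2\cos\beta+e_1'\sin\beta .$$
We have $\nabla\psi=\Psi'\cos\alpha\;e_1'-\chi\sin\alpha\;e_2$, and therefore
\begin{gather*}
\nu\cdot(q\times\nabla\psi)=\Psi'\cos\alpha\cos\beta+\chi\sin\alpha\sin\beta,\\
a\cdot\nu=\cos\alpha\cos\beta+\cos\theta\sin\alpha\sin\beta .
\end{gather*}
It follows that
\begin{multline*}
\chi\,(1-a\cdot\nu)+\nu\cdot(q\times\nabla\psi)-\Psi'\\
=(\chi-\Psi')(1-\cos\alpha\cos\beta)+\chi(1-\cos\theta)\sin\alpha\sin\beta .
\end{multline*}
The right-hand side is nonnegative, by \eqref{Psi} and since $1-\cos\alpha\cos\beta\ge|\sin\alpha\sin\beta|$. We integrate against $m$, recall that $\Psi'=g-A_g$, and use \eqref{closed} and \eqref{chi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sphere}]
Set
$$
S=\iint(1-\nu\cdot\bar\nu)\,dm\,dm=1-|b|^2,\qquad T=\iint(1-\nu\cdot\bar\nu)\,Y(p\cdot q)\,dm\,dm .
$$
By \eqref{sph} and Lemma \ref{L-ker}, $T$ is finite. Note that $\zeta(p)=\int(1-\nu(p)\cdot\nu(q))\,dm(q)\in[0,2]$ and $\int\zeta\,dm=S$. Since $(b\cdot\nu)^2\le|b|^2$,
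\begin{align*}
\int\zeta^2dm&=1-2|b|^2+\int(b\cdot\nu)^2dm\le S,\\
\int\zeta^3dm&=1-3|b|^2+\int(3-b\cdot\nu)(b\cdot\nu)^2dm\le1-|b|^4=(1+|b|^2)S .
\end{align*}

Divide \eqref{sph} by $k(-1)$ and write $h=h(-1)+\{h-h(-1)\}$. In the second piece we use $2\zeta\bar\zeta\le\zeta^2+\bar\zeta^2$, and then Lemma \ref{L-cal} with $a=\nu(p)$. We obtain
\begin{align*}
S+T&\le h_0S^2+\int\zeta(p)^2\int\frac{h(p\cdot q)-h(-1)}{k(-1)}\,dm(q)\,dm(p)\\
&\le h_0S^2+A\int(\zeta^2+\zeta^3)\,dm+\frac83AT\\
&\le\left\{(1-|b|^2)(h_0+2A)+3A|b|^2\right\}S+\frac83AT .
\end{align*}
By Lemma \ref{L-ker}, the coefficients of $S$ and $T$ in the last line are both less than $1$. Hence $S=0$, and $\nu$ is constant.
\end{proof}

\section{Flatness of homogeneous limits and of stable cones}

We start with an observation valid in every dimension. Let $w$ be homogeneous of degree zero, with $Dw=\nu\mu$. In polar coordinates $x=rp$ we have $\nu=\nu(p)$ and $\mu=r^{n-2}dr\,dm(p)$, where $\nu m$ is the gradient of $w$ on the sphere. The exchange $r\leftrightarrow\bar r$, with the angular variables fixed, preserves $\mathcal K$. Therefore
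\begin{equation}\label{anti}
\iint(\nu-\bar\nu)(\psi-\bar\psi)\dK=0\quad\text{for radial }\psi\in C_c^\infty(\re^n\setminus\{0\}),
\end{equation}
provided that the integral converges absolutely. This is so under \eqref{BV} and \eqref{en}, and also for smooth cones.

\begin{prop}\label{P3}
Let $w\in BV_{\rm loc}(\re^3)$ be homogeneous of degree zero and not constant. Assume that $Dw=\nu\mu$ satisfies \eqref{BV}. Assume also that \eqref{key} holds, with absolutely convergent integrals, for all $|b|\le1$ and all radial $\eta\in C_c^\infty(\re^3\setminus\{0\})$.

Then, $w$ is a step function.
\end{prop}

\begin{proof}
Multiplying $w$ by a constant, we may assume $m(S^2)=1$. By \eqref{anti}, the second integral in \eqref{key} vanishes. With $x=e^\rho p$, $\bar x=e^{\bar\rho}q$, and $\tau=\rho-\bar\rho$, we have
$$d\mathcal K=e^{\kappa(\rho+\bar\rho)}N_\tau(p\cdot q)\,d\rho\,d\bar\rho\,dm(p)\,dm(q).$$
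Take $\eta=e^{-\kappa\rho}\chi(\rho)$, where $\chi\in C_c^\infty(\re)$ and $\int\chi^2=1$. The first integral in \eqref{key} equals $2\iint(1-\nu\cdot\bar\nu)k\,dm\,dm$. For fixed $\tau$,
$$
\int(\eta-\bar\eta)^2e^{\kappa(\rho+\bar\rho)}d\rho=2\{\cosh(\kappa\tau)-1\}+\int\{\chi(\rho)-\chi(\rho-\tau)\}^2d\rho .
$$
The last integral is nonnegative. It is at most $\tau^2\|\chi'\|_{L^2}^2\le2\kappa^{-2}\|\chi'\|^2_{L^2}\{\cosh(\kappa\tau)-1\}$.

The case $b=0$ now shows that $\iint h\,dm\,dm<\infty$. For $b=\int\nu\,dm$ we have $\zeta\ge0$, and we obtain \eqref{sph} with an extra factor $1+\kappa^{-2}\|\chi'\|^2_{L^2}$ on the right. Dilating $\chi$, we make $\|\chi'\|_{L^2}$ as small as we wish. So \eqref{sph} holds, and Theorem \ref{sphere} gives that $\nu$ is a constant vector $e$. Then $w$ is a nondecreasing function of $e\cdot x$. Being homogeneous and not constant, it is a step function.
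\end{proof}

\begin{prop}\label{P4}
Let $w$ be a blow-down of a bounded solution of \eqref{eq} in $\re^4$ with $\partial_{x_4}u>0$. Assume that $w$ is homogeneous of degree zero and not constant.

Then, $w$ is a step function.
\end{prop}

\begin{proof}
By \eqref{mon} and \eqref{anti}, $\nu_4(x)\int|\nu-\bar\nu|^2K\,d\mu(\bar x)=0$ for $\mu$-almost every $x$. If $\nu_4>0$ on a set of positive measure, then $\nu$ is constant and we are done.

Otherwise, $w$ depends only on $x'\in\re^3$. Then $\mu=\mu'\otimes dx_4$, and $\mu'$ satisfies \eqref{BV} in $\re^3$. We use \eqref{key} with the test function $\eta(x')\chi(x_4)$, where $\int\chi^2=1$, and we integrate first in $x_4$ and $t=\bar x_4-x_4$. Note that
$$
\int_\re K\,dt=c\,|x'-\bar x'|^{-3-2s},\qquad\int_\re t^2K\,dt=c'|x'-\bar x'|^{-1-2s},
$$
and
$$\int\{\eta\chi(x_4)-\bar\eta\chi(x_4+t)\}^2dx_4=(\eta-\bar\eta)^2+\eta\bar\eta\int\{\chi(x_4)-\chi(x_4+t)\}^2dx_4 .$$
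We obtain \eqref{key} in $\re^3$ for $(\mu',\nu)$, up to an error bounded by
$$C\|\chi'\|_{L^2}^2\iint|\eta\bar\eta|\,|x'-\bar x'|^{-1-2s}d\mu'd\mu' .$$
This double integral is finite by \eqref{nearfar}, so the error disappears as $\|\chi'\|_{L^2}\to0$. The case $b=0$ gives \eqref{en}, and hence absolute convergence. Proposition \ref{P3} now applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $w$ be the indicator function of $E$. The translates of $E$ have zero nonlocal mean curvature, so the components of $\nu$ are Jacobi fields:
$$\text{p.v.}\int(\nu-\bar\nu)K\,d\mu(\bar x)=\frac\nu2\int|\nu-\bar\nu|^2K\,d\mu(\bar x)\quad\text{on }\partial E\setminus\{0\};$$
see, for instance, \cite[proof of Lemma 2.4]{T}. Thus \eqref{jac} holds for $\psi\in C_c^\infty(\partial E\setminus\{0\})$. We take $\xi=\eta\zeta$ in \eqref{stcone} and use the identity
$$(\eta\zeta-\bar\eta\bar\zeta)^2=(\zeta-\bar\zeta)(\eta^2\zeta-\bar\eta^2\bar\zeta)+\zeta\bar\zeta(\eta-\bar\eta)^2 .$$
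By \eqref{jac} with $\psi=\eta^2\zeta$, the first term on the right has integral $-\iint|\nu-\bar\nu|^2(b\cdot\nu)\eta^2\zeta\dK$. This gives \eqref{pre}, and \eqref{key} follows as in Lemma \ref{L-stab}. A smooth cone satisfies \eqref{BV}, so Proposition \ref{P3} concludes the proof.
\end{proof}

\section{From flat blow-downs to 1-D symmetry}

\begin{proof}[Proof of Theorem \ref{flat}]
Consider the excess
$$
\mathcal X(R)=R^{1-n}\min_{|e|=1}\int_{B_R}|\nu-e|^2d\mu=2R^{1-n}\Big\{\mu(B_R)-\Big|\int_{B_R}\nabla u\,dx\Big|\Big\},
$$
which is continuous in $R$. By the hypothesis and Lemma \ref{L-comp} i), $\mathcal X(R)\to0$ as $R\to\infty$, and $\mu(B_R)\ge cR^{n-1}$ for large $R$. For such $R$ the minimum is attained at the direction $e(R)$ of $\int_{B_R}\nabla u$.

If $\mathcal X\equiv0$, then $\nu$ is constant and $u$ is 1-D. Otherwise $\mathcal X(R)>0$ for all large $R$, and we will reach a contradiction.

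\textbf{Step 1}: \emph{normalization}. Let $R_j$ be a maximum point of $\mathcal X(R)/R$ on $[j,\infty)$, and set $\eps_j^2=\mathcal X(R_j)$. Then $\eps_j\to0$ and $\mathcal X(rR_j)\le r\eps_j^2$ for $r\ge1$. Let $\mu_j$, $\nu_j$, and $\mathcal K_j$ correspond to $u(R_j\,\cdot)$, and set
$$z_j=\frac{\nu_j-e(R_j)}{\eps_j}.$$
By definition,
\begin{equation}\label{norm}
\int_{B_1}|z_j|^2d\mu_j=1,\qquad\int_{B_1}z_j\,d\mu_j=-\frac{\eps_j}2\,e(R_j).
\end{equation}
The lower bound on $\mu(B_R)$ gives $|e(2rR_j)-e(rR_j)|\le C\eps_jr^{1/2}$ for $r\geq1$. Summing over dyadic values of $r$, we deduce that for $r\ge1$
\begin{equation}\label{growth}
\int_{B_r}|z_j|^2d\mu_j\le Cr^n,\qquad\int_{\re^n\setminus B_r}\frac{1+|z_j|^2}{|x|^{n+2s}}\,d\mu_j\le Cr^{-2s}.
\end{equation}

Along a subsequence, $\mu_j$ converges weakly to $\mu_\infty$, a positive multiple of the area measure of a hyperplane $H\ni0$. By \eqref{growth}, we may also assume that $z_j\mu_j\rightharpoonup z\mu_\infty$, where $\int_{B_r}|z|^2d\mu_\infty\le Cr^n$ for $r\geq1$. Since $\mu_\infty(\partial B_1)=0$, \eqref{norm} and Cauchy-Schwarz give $\int_{B_1}z\,d\mu_\infty=0$.

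\textbf{Step 2}: \emph{a Caccioppoli inequality}. We use \eqref{key} with $b=e(R_j)$, so that $\zeta=\eps_j^2|z_j|^2/2$. After symmetrizing its first integral, the integrand on the left is
\begin{multline*}
\frac{\eps_j^2}2\left\{|z_j-\bar z_j|^2(\eta^2+\bar\eta^2)+(|z_j|^2-|\bar z_j|^2)(\eta^2-\bar\eta^2)\right\}\\
=\eps_j^2\left\{|\eta z_j-\bar\eta\bar z_j|^2-z_j\cdot\bar z_j(\eta-\bar\eta)^2\right\}.
\end{multline*}
Therefore,
\begin{equation}\label{cacc}
\iint|\eta z_j-\bar\eta\bar z_j|^2\dK_j\le\iint\Big(z_j\cdot\bar z_j+\frac{\eps_j^2}4|z_j|^2|\bar z_j|^2\Big)(\eta-\bar\eta)^2\dK_j .
\end{equation}
Since $\eps_j|z_j|\le2$, the first factor on the right is at most $|z_j|^2+|\bar z_j|^2$ in absolute value. By \eqref{cut} and \eqref{growth}, the right-hand side is bounded. Writing $\eta(z_j-\bar z_j)=(\eta z_j-\bar\eta\bar z_j)+(\bar\eta-\eta)\bar z_j$, we get
\begin{equation}\label{enz}
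\iint|z_j-\bar z_j|^2\eta^2\dK_j\le C_\eta .
\end{equation}

\textbf{Step 3}: \emph{the limit $z$ vanishes}. Let $\psi\in C_c^\infty(\re^n)$. By \eqref{jac} and \eqref{enz},
$$\Big|\iint(z_j-\bar z_j)(\psi-\bar\psi)\dK_j\Big|\le C\eps_j .$$
Let $\theta_\delta\in[0,1]$ be a continuous function of $|x-\bar x|$, equal to $0$ on $[0,\delta]$ and to $1$ on $[2\delta,\infty)$. By \eqref{nearfar} and \eqref{enz}, inserting $\theta_\delta$ changes the last integral by $O(\delta^{1/2-s})$. With $\theta_\delta$ inserted we may let $j\to\infty$, using the weak convergence of $z_j\mu_j\otimes\mu_j$ and the tail bound in \eqref{growth}. We find
$$
\Big|\int_Hz(x)\int_H\theta_\delta\,\frac{\psi(x)-\psi(\bar x)}{|x-\bar x|^{n+2s}}\,d\bar x\,dx\Big|\le C\delta^{1/2-s}.
$$
As $\delta\to0$, the inner integral tends to a positive multiple of $(-\Delta_H)^{1/2+s}\psi$, and it stays bounded by $C(1+|x|)^{-n-2s}$. Hence $(-\Delta_H)^{1/2+s}z=0$ in $H\simeq\re^{n-1}$, in the sense of distributions.

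By \cite{Fa}, a distributional solution of $(-\Delta)^\sigma z=0$ in $\re^d$, with $0<\sigma<1$ and $\int|z|(1+|x|)^{-d-2\sigma}dx<\infty$, is affine. The bound $\int_{B_r\cap H}|z|^2\le Cr^n$ forces $z$ to be constant. Its mean on $B_1\cap H$ is zero, so $z=0$.

\textbf{Step 4}: \emph{conclusion}. Take $\eta\in C_c^\infty(B_2)$ with $\eta=1$ in $B_1$, and split the right-hand side of \eqref{cacc} using $\theta_\delta$. By \eqref{nearfar} and \eqref{growth}, the part with the factor $1-\theta_\delta$ is $O(\delta^{1-2s})$. In the part with $\theta_\delta$, the quartic term is at most $C_\delta\eps_j^2$. The term with $z_j\cdot\bar z_j$ tends to $0$, by \eqref{growth} and because $z_j\mu_j\rightharpoonup0$. Thus the right-hand side of \eqref{cacc} tends to $0$.

On the left, we keep only the points $x\in B_1$ and $\bar x\in B_3\setminus B_2$. By \eqref{norm}, the left-hand side is at least $c\,\mu_j(B_3\setminus B_2)$, which has a positive limit. This is the desired contradiction.
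\end{proof}

\section{1-D symmetry in $\re^3$ and $\re^4$}

\begin{proof}[Proof of Theorem \ref{T2}]
In both cases $u$ is stable, and we may assume that it is not constant. By Lemma \ref{L-hom}, every blow-down of $u$ is homogeneous of degree zero and not constant. If $n=3$, it is a step function by Lemma \ref{L-comp} ii) and Proposition \ref{P3}. If $n=4$, the same holds by Proposition \ref{P4}, after a rotation. Theorem \ref{flat} then shows that $u$ is 1-D.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
For $s\ge1/2$ this is \cite[Theorem 1.5]{CC}. Let $s<1/2$. Theorems 1.2 and 1.4 of \cite{CC} state that, for every $f$ and all $R>2$,
$$\frac{d_s}2\int_{C_R}\lambda^{1-2s}|\nabla v|^2dx\,d\lambda+\int_{B_R}\{G(u)-c_u\}\,dx\le CR^{n-2s}.$$
This holds for bounded global minimizers and layer solutions in any dimension, and for bounded monotone solutions when $n=3$. Thus $u$ satisfies \eqref{pot}. Since $u$ is stable, Theorem \ref{T2} applies.
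\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Part ii) follows from Theorem \ref{T2} and the estimate just quoted. For i), take $G=(1-u^2)^2/4$, so that $c_u\ge0$. By \cite[Theorem 2.6]{CCS2}, every stable solution with $|u|<1$ satisfies $\int_{B_R}G(u)\le CR^{n-2s}$ for $R\ge1$, in every dimension $n\geq2$. Hence \eqref{pot} holds for stable solutions in $\re^3$ and for monotone solutions in $\re^4$, and Theorem \ref{T2} applies again.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Am} R.~V. Ambartzumian, \emph{Combinatorial Integral Geometry}, Wiley, 1982.

\bibitem{AC} L. Ambrosio and X. Cabr\'e, Entire solutions of semilinear elliptic equations in $\re^3$ and a conjecture of De Giorgi, J. Amer. Math. Soc. 13 (2000).

\bibitem{BFV} B. Barrios, A. Figalli, and E. Valdinoci, Bootstrap regularity for integro-differential operators and its application to nonlocal minimal surfaces, Ann. Sc. Norm. Super. Pisa 13 (2014).

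\bibitem{CC1} X. Cabr\'e and E. Cinti, Energy estimates and 1-D symmetry for nonlinear equations involving the half-Laplacian, Discrete Contin. Dyn. Syst. 28 (2010).

\bibitem{CC} X. Cabr\'e and E. Cinti, Sharp energy estimates for nonlinear fractional diffusion equations, Calc. Var. PDE 49 (2014). Numbering as in the arXiv version (2012).

\bibitem{CCS1} X. Cabr\'e, E. Cinti, and J. Serra, Stable $s$-minimal cones in $\re^3$ are flat for $s\sim1$, J. Reine Angew. Math. 764 (2020).

\bibitem{CCS2} X. Cabr\'e, E. Cinti, and J. Serra, Stable solutions to the fractional Allen-Cahn equation in the nonlocal perimeter regime, arXiv:2111.06285.

\bibitem{CFRS} X. Cabr\'e, A. Figalli, X. Ros-Oton, and J. Serra, Stable solutions to semilinear elliptic equations are smooth up to dimension 9, Acta Math. 224 (2020).

\bibitem{CSP} X. Cabr\'e and T. Sanz-Perela, A universal H\"older estimate up to dimension 4 for stable solutions to half-Laplacian semilinear equations, arXiv:2110.02245.

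\bibitem{CSi1} X. Cabr\'e and Y. Sire, Nonlinear equations for fractional Laplacians I, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 31 (2014).

\bibitem{CSi2} X. Cabr\'e and Y. Sire, Nonlinear equations for fractional Laplacians II, Trans. Amer. Math. Soc. 367 (2015).

\bibitem{CSM} X. Cabr\'e and J. Sol\`a-Morales, Layer solutions in a half-space for boundary reactions, Comm. Pure Appl. Math. 58 (2005).

\bibitem{CRS} L. Caffarelli, J.-M. Roquejoffre, and O. Savin, Nonlocal minimal surfaces, Comm. Pure Appl. Math. 63 (2010).

\bibitem{CS} L. Caffarelli and L. Silvestre, An extension problem related to the fractional Laplacian, Comm. PDE 32 (2007).

\bibitem{CDSV} H. Chan, S. Dipierro, J. Serra, and E. Valdinoci, Nonlocal approximation of minimal surfaces: optimal estimates from stability, arXiv:2308.06328.

\bibitem{CFFFS} H. Chan, X. Fern\'andez-Real, A. Figalli, E. Florit-Simon, and J. Serra, Stable solutions of the Allen-Cahn equation in dimension three are one-dimensional, arXiv:2609.30194.

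\bibitem{CSV} E. Cinti, J. Serra, and E. Valdinoci, Quantitative flatness results and $BV$-estimates for stable nonlocal minimal surfaces, J. Differential Geom. 112 (2019).

\bibitem{DdPW} J. D\'avila, M. del Pino, and J. Wei, Nonlocal $s$-minimal surfaces and Lawson cones, J. Differential Geom. 109 (2018).

\bibitem{DFV} S. Dipierro, A. Farina, and E. Valdinoci, A three-dimensional symmetry result for a phase transition equation in the genuinely nonlocal regime, Calc. Var. PDE 57 (2018).

\bibitem{DSTV} S. Dipierro, J. Serra, R. Tsiamis, and E. Valdinoci, Stable $s$-minimal hypersurfaces in dimensions seven and eight, arXiv:2611.17249.

\bibitem{DSV} S. Dipierro, J. Serra, and E. Valdinoci, Improvement of flatness for nonlocal phase transitions, Amer. J. Math. 142 (2020).

\bibitem{Fa} M.~M. Fall, Entire $s$-harmonic functions are affine, Proc. Amer. Math. Soc. 144 (2016).

\bibitem{FS} A. Figalli and J. Serra, On stable solutions for boundary reactions: a De Giorgi-type result in dimension $4+1$, Invent. Math. 219 (2020).

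\bibitem{FV} A. Figalli and E. Valdinoci, Regularity and Bernstein-type results for nonlocal minimal surfaces, J. Reine Angew. Math. 729 (2017).

\bibitem{FrS} R.~L. Frank and R. Seiringer, Non-linear ground state representations and sharp Hardy inequalities, J. Funct. Anal. 255 (2008).

\bibitem{GG} N. Ghoussoub and C. Gui, On a conjecture of De Giorgi and some related problems, Math. Ann. 311 (1998).

\bibitem{GL} C. Gui and Q. Li, Some energy estimates for stable solutions to fractional Allen-Cahn equations, Calc. Var. PDE 59 (2020).

\bibitem{LLW} Y. Liu, T. Luo, K. Wang, J. Wei, Y. Wei, and K. Wu, Stable De Giorgi conjecture of the Allen-Cahn equation in $\re^3$, arXiv:2609.21680.

\bibitem{OAI} OpenAI, A positive resolution of De Giorgi's conjecture in dimension eight, preprint (2026), github.com/openai/math.

\bibitem{Sa1} O. Savin, Rigidity of minimizers in nonlocal phase transitions, Anal. PDE 11 (2018).

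\bibitem{Sa2} O. Savin, Rigidity of minimizers in nonlocal phase transitions II, Anal. Theory Appl. 35 (2019).

\bibitem{SV} O. Savin and E. Valdinoci, Regularity of nonlocal minimal cones in dimension 2, Calc. Var. PDE 48 (2013).

\bibitem{SiV} Y. Sire and E. Valdinoci, Fractional Laplacian phase transitions and boundary reactions: a geometric inequality and a symmetry result, J. Funct. Anal. 256 (2009).

\bibitem{SZ} P. Sternberg and K. Zumbrun, Connectivity of phase boundaries in strictly convex domains, Arch. Rational Mech. Anal. 141 (1998).

\bibitem{T} R. Tsiamis, Stable $s$-minimal cones in $\re^3$ are flat for $s$ close to zero, arXiv:2608.21340.

\bibitem{W} K. Wang, A new proof of Savin's theorem on Allen-Cahn equations, J. Eur. Math. Soc. 19 (2017).

\bibitem{WW} K. Wang and Y. Wang, Improvement of flatness for stationary nonlocal minimal surfaces, arXiv:2612.16649.

\end{thebibliography}

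\end{document}
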